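# Curvature Flow in a Rough Incompressible Velocity Field: Well-posedness in the plane and instability in space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study closed curves that move by their curvature while being carried by a divergence-free velocity field. In the plane, we prove that every stream function in $L^1_tC^0_x$ determines a unique evolution, which is the common limit of all smooth approximations and depends continuously on the stream function. This covers the divergence-free fields of DiPerna–Lions and of Ambrosio, with no restriction coming from parabolic scaling. It also covers fields that are only distributions. The proof relies on a weighted estimate showing that the length created by a perturbation is dissipated after a delay proportional to its size. In three dimensions we show that the corresponding statement is false, already at the zero field.

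**Keywords.** Curve shortening flow, level set equation, transport term, DiPerna–Lions theory, stability.

**AMS classifications.** 53E10, 35K93, 35Q49, 35D40.

## 1 Introduction

The motion of an embedded plane curve by its curvature has been understood since the work of Gage and Hamilton [GH] and Grayson [Gr]. Evans and Spruck [ES] and Chen, Giga and Goto [CGG] then defined a unique global evolution in every dimension by the level set method.

When the interface lies in an incompressible fluid with velocity $b$, its normal velocity is
$$V=\kappa+b\cdot\nu,\qquad \operatorname{div}b=0, \tag{1.1}$$
where $\kappa$ is the curvature and $\nu$ the unit normal. The level set form of (1.1) reads
$$\partial_tu+b\cdot\nabla u=|\nabla u|\operatorname{div}\frac{\nabla u}{|\nabla u|}. \tag{1.2}$$

The theory of viscosity solutions applies to (1.2) when $b$ is Lipschitz [GGIS]. Without the curvature term, DiPerna and Lions [DL] and Ambrosio [Am] showed that $b\in L^1_tW^{1,1}_x$ or $b\in L^1_tBV_x$ is enough for uniqueness and stability. Takasao and Tonegawa [TT] asked how little regularity of $b$ is needed to solve (1.1), and to what extent uniqueness survives for rough fields. We consider two questions.

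- Does a rough divergence-free field, for instance one in $L^1_tW^{1,1}_x$, determine the evolution?
- Is this evolution stable under perturbation of the field?

In the plane both answers are positive, and no derivative of $b$ is needed. It suffices that the stream function be uniformly continuous in space and integrable in time. In three dimensions, smooth approximations in $L^1_tW^{1,p}_x$ with $p<2$ do not determine the evolution.

The article is organized as follows.

- Section 2 recalls the classical estimates and their limitations.
- Section 3 states the main results and compares them with earlier work.
- Section 4 outlines the method, and Section 5 states the quantitative stability theorem.
- Section 6 collects facts on smooth flows.
- Sections 7 and 8 introduce the weight and prove the stability theorem.
- Section 9 deduces the planar theorems.
- Section 10 constructs the three-dimensional example.

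## 2 Classical theory and its limitations

### 2.1 A priori estimates

Let $\gamma(t)$ be a smooth embedded closed curve of length $L(t)$, bounding a domain $E(t)\subset\mathbb R^2$. We write $\tau$ for the counterclockwise unit tangent, $J$ for the rotation by $\pi/2$, and $\nu=J\tau$. A prime on a function defined along the curve denotes the arclength derivative, so that $\tau'=\kappa\nu$. Integrals with no indicated domain are taken over the curve with respect to arclength.

Write $b=J\nabla\psi$, $b_\tau=b\cdot\tau$ and $b_\nu=b\cdot\nu$. Then $b_\nu=\psi'$, and (1.1) gives
$$\frac{d}{dt}|E(t)|=-\int(\kappa+\psi')=-2\pi. \tag{2.1}$$
For the length one has
$$\frac{dL}{dt}=-\int\kappa V\le-\frac12\int\kappa^2+\frac12\|b(t)\|_\infty^2\,L. \tag{2.2}$$

### 2.2 The limitations of the existing methods

Comparison proofs for viscosity solutions estimate $b(x)-b(y)$ at a pair of points chosen by the solution. They therefore ask for a pointwise bound on the increments of $b$.

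The varifold constructions of [LST, TT, LT] control the length by estimating $\int|b|^2$ on the curve with a trace inequality. They require $b$ to be subcritical or critical for the parabolic scaling.

That scaling sends $\psi$ to $\psi(\lambda^2t,\lambda x)$, so the norm of $L^1_tC^0_x$ is supercritical. A stream function that is small in this norm can, by acting quickly, make the curve arbitrarily long. Hence no bound on the length can hold at all times.

## 3 Equations and main results

### 3.1 Statements of the results

Fix $T>0$. Let $BUC$ denote the bounded uniformly continuous functions on $\mathbb R^2$, and consider the Bochner space
$$\mathcal X=L^1(0,T;BUC),\qquad \|\psi\|_{\mathcal X}=\int_0^T\|\psi(t)\|_\infty\,dt .$$
A stream function is called *smooth* if it is bounded on $[0,T]\times\mathbb R^2$ together with all its derivatives. Smooth stream functions are dense in $\mathcal X$.

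**I) Curves in the plane.** Let $\Omega$ be the domain enclosed by a smooth embedded closed curve of length $L_0$. For smooth $\psi$, equation (1.1) has a classical solution $E^\psi(t)$ starting from $\Omega$ and defined up to the time $T_*=|\Omega|/2\pi$ (Lemma 6.1). We set $E^\psi(t)=\emptyset$ for $t\ge T_*$.

**Theorem 3.1.** *The map $\psi\mapsto\mathbf 1_{E^\psi}$ has a unique continuous extension from $\mathcal X$ to $L^1((0,T)\times\mathbb R^2)$. For each $\psi\in\mathcal X$, its value is the indicator function of a family of sets $E(t)$ with the following properties.*

*i) For a.e. $t$, $|E(t)|=(|\Omega|-2\pi t)_+$. Inclusions between initial domains are preserved up to null sets.*

*ii) For a.e. $t$, $\mathbf 1_{E(t)}\in W^{s,1}(\mathbb R^2)$ for every $0<s<1$.*

*iii) Suppose that $\psi=\varphi+\zeta$ with $\varphi,\zeta\in\mathcal X$, $\nabla\varphi\in L^2_tL^\infty_x$ and $\|\zeta\|_{L^\infty_{t,x}}\le1/12$. Then $\mathbf 1_E\in C([0,T];L^1(\mathbb R^2))$ and $E(0)=\Omega$.*

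**II) The level set equation in the plane.** For smooth $\psi$, let $u^\psi$ be the viscosity solution of (1.2) with initial datum $u_0$.

**Theorem 3.2.** *For every $u_0\in C_c(\mathbb R^2)$, the map $\psi\mapsto u^\psi$ has a unique continuous extension from $\mathcal X$ to $L^1((0,T)\times\mathbb R^2)$. The extension is order preserving and nonexpansive in $L^\infty$ with respect to $u_0$.*

**Corollary 3.3.** *Let $b\in L^1(0,T;L^{2,1}(\mathbb R^2))$ be divergence free, where $L^{2,1}$ is the Lorentz space. This includes every divergence-free $b\in L^1(0,T;BV(\mathbb R^2))$. Let $b_n$ be space-time mollifications of $b$, or any smooth, compactly supported, divergence-free fields converging to $b$ in $L^1_tL^{2,1}_x$. Then the solutions of (1.2) with fields $b_n$ and datum $u_0\in C_c(\mathbb R^2)$ converge in $L^1$, and the limit depends only on $b$ and $u_0$.*

**III) Surfaces in space.**

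**Theorem 3.4.** *There exist $u_0\in C_c^\infty(\mathbb R^3)$ and smooth, compactly supported, divergence-free fields $b_n$ with the following properties.*

*i) $b_n\to0$ in $L^1(0,1;W^{1,p}(\mathbb R^3))$ for every $1\le p<2$, and $b_n=\operatorname{curl}A_n$ with $A_n\to0$ in $L^1_tL^\infty_x$.*

*ii) The corresponding solutions of (1.2) tend to $0$ uniformly on $[0.22,0.24]\times\mathbb R^3$.*

*iii) The solution with $b=0$ equals $1$ on $[0.22,0.24]\times B_{1/10}$.*

### 3.2 Comments and comparison with previous results

*I) The notion of solution.* Our solutions are defined as limits of smooth ones, and uniqueness means that the limit does not depend on the approximation. For general $\psi\in\mathcal X$ they are defined for a.e. $t$. Continuity in time is asserted only under the assumption of Theorem 3.1 iii). We do not claim uniqueness among Brakke flows.

The assumption in iii) holds for $\psi\in C([0,T];BUC)$. It also holds in the critical spaces $L^{2/\alpha}_tC^\alpha_x$ with $0<\alpha\le1$. To see this, mollify $\psi(t)$ at the scale $c\,(1+\|\psi(t)\|_{C^\alpha})^{-1/\alpha}$ with $c$ small.

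*II) Curvature flow with a transport term.* Liu, Sato and Tonegawa [LST] and Takasao and Tonegawa [TT] constructed Brakke flows for subcritical Sobolev fields. In the plane, [TT] requires $b\in L^q_tW^{1,p}_x$ with $q>2$, $p\ge4/3$ and $1/p+1/q<1$. Liu and Tonegawa [LT] reached a critical Sobolev space for plane curves.

These works need no condition on the divergence, but they give existence without uniqueness. Section 9.1 of [TT] contains a compressible field for which uniqueness fails.

Hershkovits and White [HW] developed the set-theoretic theory for regular fields. Krämer, Laux and Takasao [KLT] treated generic level sets for weighted flows under a one-sided bound on the weight. To our knowledge, no stability theorem was available for general supercritical incompressible fields.

*III) Linear transport.* Corollary 3.3 is false without curvature. De Lellis and Giri [DG] found a bounded divergence-free planar field for which two smoothings lead to different limits. The analogue of Theorem 3.1 ii) also fails for transported scalars, since Sobolev fields can destroy all their fractional regularity [ACM]. By a change of time variable, our planar results hold with any positive coefficient in front of the curvature.

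*IV) The uniform norm cannot be replaced by an $L^p$ norm.* Let $T<1/2$, and let $\Gamma(t)$ be the circle of center $(t,0)$ and radius $\sqrt{1-2t}$. Multiply $-x_2$ by a smooth cut-off that equals $1$ near $\Gamma(t)$ and is supported within distance $1/n$ of it. These stream functions are uniformly bounded and tend to $0$ in $L^\infty_tL^p_x$ for all $p<\infty$. Yet each of them produces the translating circles $\Gamma(t)$.

## 4 Sketch of the method

This section is only an outline. Consider a family of solutions depending on a parameter $s$, all enclosing the same area. The normal displacement $w$ produced by varying $s$ has zero mean, so $w=\Psi'$ for some function $\Psi$ on the curve. Incompressibility implies that $\Psi$ obeys a maximum principle involving no derivative of the stream function.

Suppose that $|\Psi|\le m$ and that the drift has been switched off. The length varies with the parameter according to $\partial_sL=-\int\kappa\Psi'$. Now $\int\kappa^2$ is the dissipation rate of $L$, and $\int(\Psi')^2$ is controlled by the dissipation rate of $\int\Psi^2$. This leads to
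$$\partial_sL+\partial_tQ\le0,\qquad 0\le Q\le\tfrac32\,mL .$$

Thus length is transported along the time axis at speed at most $3m/2$. We integrate this inequality against a weight whose support retreats at least that fast. Such a weight exists for all final times outside a set controlled by a maximal function.

Several ingredients have known counterparts.

- The norm of $\mathcal X$ is, up to normalization, that of Hofer [Ho]. Oh and Müller [OM] used it to define continuous Hamiltonian flows.
- The Hamiltonian nature of curvature flow is classical for Lagrangian submanifolds; see [TY].
- Regularization after a delay determined by an area was found for curve shortening flow by Sobnack and Topping [ST].
- Discarding a small set controlled by a maximal function is the technique of Crippa and De Lellis [CD]. Propagating regularity against a weight that solves a dual transport problem is due to Bresch and Jabin [BJ].
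- Comparing with an unperturbed solution at every scale follows Caffarelli [Ca].

## 5 Stability results

Let $0<\delta\le1/12$ and $A\ge0$. We consider smooth stream functions with a decomposition into smooth parts,
$$\psi=\varphi+\zeta,\qquad \int_0^T\|\nabla\varphi(t)\|_\infty^2\,dt\le A. \tag{5.1}$$
A time $t_0\in(0,T]$ is called *$\delta$-good* for $\zeta$ if
$$\int_{t_0-h}^{t_0}\|\zeta(t)\|_\infty\,dt\le\delta h\qquad\text{for all }0<h\le t_0. \tag{5.2}$$
By the one-sided maximal inequality of F. Riesz,
$$\big|\{t_0\in(0,T]:\ t_0\text{ is not }\delta\text{-good}\}\big|\le\delta^{-1}\|\zeta\|_{\mathcal X}. \tag{5.3}$$

**Theorem 5.1.** *Let $\psi=\varphi+\zeta$ and $\tilde\psi=\tilde\varphi+\tilde\zeta$ satisfy (5.1), and let $t_0$ be $\delta$-good for both $\zeta$ and $\tilde\zeta$. Set $\varepsilon=\|\varphi-\tilde\varphi\|_{\mathcal X}+\|\zeta-\tilde\zeta\|_{\mathcal X}$. Then*
$$|E^\psi(t_0)\,\triangle\,E^{\tilde\psi}(t_0)|\le CL_0\,t_0^{3\delta}\,\varepsilon^{1/2-3\delta}. \tag{5.4}$$
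*Moreover, for $z\in\mathbb R^2$ with $|z|^2\le t_0$,*
$$|E^\psi(t_0)\,\triangle\,(E^\psi(t_0)+z)|\le CL_0\,t_0^{3\delta}\,|z|^{1-6\delta}. \tag{5.5}$$
*The constant $C$ depends only on $A$.*

No smallness of $\zeta$ in terms of $A$ is required. This is what allows us to reach every element of $\mathcal X$.

## 6 Technical lemmas

### 6.1 Smooth flows

We need Grayson's theorem in the presence of a smooth drift. The proof adapts arguments of Huisken [H2, H3] and White [Wh].

**Lemma 6.1.** *Let $\psi$ be smooth, and extend it smoothly beyond $T$. Then (1.1) has a unique solution by smooth embedded curves on $[0,T_*)$, and $L(t)\to0$ as $t\to T_*$. The solution depends smoothly on parameters entering the initial curve and the stream function smoothly.*

*Proof.* Local existence, uniqueness, smooth dependence, and continuation while the curvature stays bounded are standard parabolic theory; see [An1]. Let $[0,T_1)$ be the maximal interval of existence.

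*First step: a chord-arc bound.* Parametrize the flow by $\partial_tX=\kappa\nu+b(t,X)$. For two points of the curve, let $d$ be their distance and $\ell\le L/2$ the length of the shorter arc between them. Set
$$R=\frac{L}{\pi d}\sin\frac{\pi\ell}{L},$$
extended by $1$ on the diagonal.

The derivative $\partial_t\log R$ is linear in the velocity. By Huisken's distance comparison [H3], the contribution of $\kappa\nu$ is nonpositive at an off-diagonal maximum of $R$.

The drift changes each of $\log d$, $\log\ell$ and $\log L$ at a rate at most $\|\nabla b\|_\infty$. The derivative of $\log(L\sin(\pi\ell/L))$ is a convex combination of those of $\log L$ and $\log\ell$, because $0\le x\cot x\le1$ on $(0,\pi/2]$. Hence $\max R$ grows at most like $e^{2\|\nabla b\|_\infty t}$.

The curves therefore remain embedded, $T_1\le T_*$ by (2.1), and
$$\ell\le Cd\qquad\text{on }[0,T_1). \tag{6.1}$$

By (2.2), $e^{-Ct}L$ is nonincreasing. If $L\to0$ at $T_1$, then $T_1=T_*$ by (2.1) and the proof is complete. Assume instead that $L$ is bounded below.

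*Second step: Gaussian densities.* For $x_0\in\mathbb R^2$, set
$$G=\frac{e^{-|x-x_0|^2/4(T_1-t)}}{\sqrt{4\pi(T_1-t)}},\qquad Z=\kappa+\frac{(x-x_0)\cdot\nu}{2(T_1-t)} .$$
Huisken's monotonicity formula [H2] becomes
$$\frac d{dt}\int G=-\int(Z^2+b_\nu Z)G\le-\frac12\int Z^2G+\frac12\|b\|_\infty^2\int G. \tag{6.2}$$
So $\int G$ has a limit $\Theta(x_0)$, and $(T_1-t_k)\int Z^2G\to0$ along some sequence $t_k\to T_1$.

The curves $(\gamma(t_k)-x_0)/\sqrt{T_1-t_k}$ satisfy (6.1), and their lengths tend to infinity. Along a subsequence, either they leave every compact set, or they converge in $C^1_{\rm loc}$ to one complete unbounded curve with $\kappa=-x\cdot\nu/2$.

On such a curve $\kappa e^{-|x|^2/4}$ is constant and $|\kappa|\le|x|/2$. It is therefore a line through the origin. Since (6.1) controls the Gaussian tails, we obtain $\Theta(x_0)\le1$.

*Third step: blow-up.* Choose $(x_k,s_k)$ at which $|\kappa|$ attains its maximum $K_k\to\infty$ over the time interval $[0,s_k]$. We may assume $x_k\to x_0$. Rescale parabolically by $K_k$ around $(x_k,s_k)$.

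A subsequence converges smoothly to an ancient solution without drift. It has infinite length, satisfies (6.1), and has $|\kappa|=1$ at the space-time origin.

By (6.2), its Gaussian integrals centered at that point are at most $\Theta(x_0)\le1$. By monotonicity they are at least $1$. Equality in the monotonicity formula makes each negative time slice a self-shrinker, hence a line. This contradicts $|\kappa|=1$ at the origin. $\square$

We will also use the following consequence of the area formula. If $E_s$ is a smooth family of domains whose boundaries move with normal velocity $w$ in the parameter $s$, then
$$|E_{s_1}\triangle E_{s_2}|\le\int_{s_1}^{s_2}\Big(\int|w|\Big)\,ds. \tag{6.3}$$

### 6.2 Viscosity solutions

We recall standard facts for smooth fields, valid in any dimension [ES, GGIS, BSS, Gi].

- For $u_0\in C_c$, equation (1.2) has a unique continuous viscosity solution. The comparison principle holds in the whole space and in bounded cylinders. In particular, the solution is nonexpansive in $L^\infty$ with respect to $u_0$.
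- Solutions are stable under locally uniform convergence of the equation, including a vanishing coefficient in front of the curvature.
- Disjoint compact components of a level set evolve independently. A smooth component follows the classical flow as long as the latter exists.
- When $b=0$, the distance between two disjoint compact evolving sets does not decrease.

In the plane, a component whose length tends to zero disappears, by comparison with small shrinking discs. Together with Lemma 6.1, this has two consequences.

First, if $u_0$ is supported in a disc $D$, then $u^\psi(t)$ vanishes outside the evolution of $D$. That evolution has area at most $|D|$.

Second, let $u_0\in C_c^\infty$ and let $\lambda\ne0$ be a regular value. Then $\{u_0=\lambda\}$ consists of finitely many disjoint curves. Let $E_i^\psi(t)$ be the evolutions of the domains they enclose. Up to a null set, whether $u^\psi(t,x)>\lambda$ is determined by the parity of the number of $E_i^\psi(t)$ containing $x$. Therefore
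$$\big|\{u^\psi(t)>\lambda\}\triangle\{u^{\tilde\psi}(t)>\lambda\}\big|\le\sum_i\big|E_i^\psi(t)\triangle E_i^{\tilde\psi}(t)\big|. \tag{6.4}$$

## 7 Linearized equation and weight

### 7.1 The linearized equation

Consider a smooth family $X^s(t,\cdot)$ of solutions of (1.1) for $t\ge t_1$, with stream functions $\psi^s$. Fix $s$ and set
$$w=\partial_sX^s\cdot\nu,\qquad f=\partial_s\psi^s,\qquad B(t)=\|\nabla\psi^s(t)\|_\infty .$$

**Lemma 7.1.** *Suppose that $w=\Psi_1'$ at time $t_1$, for a smooth function $\Psi_1$ on the curve. Then $w=\Psi'$ at later times, where $\Psi(t_1)=\Psi_1$ and*
$$\|\Psi(t)\|_\infty\le\|\Psi_1\|_\infty+\int_{t_1}^t\|f(r)\|_\infty\,dr, \tag{7.1}$$
$$\frac d{dt}\int\Psi^2\le-\int w^2+2B^2\int\Psi^2+2\int|\Psi f|, \tag{7.2}$$
$$\frac d{dt}\int|w|\le\|\nabla f(t)\|_\infty\,L. \tag{7.3}$$

*Proof.* Let $D_t$ be the time derivative along normal trajectories. The arclength element changes at the relative rate $-\kappa V$. Hence, for any function $F$ on the curve,
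$$D_t(F')=(D_tF)'+\kappa VF'. \tag{7.4}$$

Write the neighboring curves as normal graphs. The first variations of $V$, $\kappa$ and $\nu$ are $D_tw$, $w''+\kappa^2w$ and $-w'\tau$. Linearizing (1.1) gives
$$D_tw=w''+\kappa^2w+(\nu\cdot\partial_\nu b)\,w-b_\tau w'+f' .$$
Since $\operatorname{div}b=0$,
$$\nu\cdot\partial_\nu b=-\tau\cdot\partial_\tau b=\kappa b_\nu-(b_\tau)' .$$
The equation thus takes the conservative form
$$D_tw=(w'-b_\tau w+f)'+\kappa Vw. \tag{7.5}$$

Define $\Psi$ as the solution of
$$D_t\Psi=\Psi''-b_\tau\Psi'+f,\qquad\Psi(t_1)=\Psi_1 .$$
By (7.4), $\Psi'$ solves (7.5) with the same initial value as $w$. Hence $\Psi'=w$, and (7.1) is the maximum principle.

Next,
$$\frac d{dt}\int\Psi^2=-2\int w^2-2\int b_\tau\Psi w-\int(\kappa^2+\kappa b_\nu)\Psi^2+2\int\Psi f .$$
We have $2|b_\tau\Psi w|\le w^2+B^2\Psi^2$ and $-\kappa^2-\kappa b_\nu\le B^2/4$, which gives (7.2).

Finally, by (7.5) and Kato's inequality,
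$$\frac d{dt}\int|w|=\int\operatorname{sign}(w)\,\big(w''-(b_\tau w)'+f'\big)\le\int|f'| .$$
This proves (7.3). $\square$

The next lemma converts a bound on $\Psi$ into a bound on the swept area.

**Lemma 7.2.** *In the setting of Lemma 7.1, suppose that on the interval $I=[t_0-h/4,t_0]$,*
$$L\le L_*,\qquad|\Psi|\le M,\qquad\int_I\|f\|_\infty\,dt\le M,\qquad\int_IB^2\,dt\le A .$$
*Then, at time $t_0$,*
$$\int|w|\le L_*\Big(\frac{2\sqrt{3+2A}\;M}{\sqrt h}+\int_I\|\nabla f\|_\infty\,dt\Big).$$

*Proof.* Integrating (7.2) over $I$ gives $\int_I\big(\int w^2\big)dt\le(3+2A)M^2L_*$. So at some time in $I$ we have $\int w^2\le4(3+2A)M^2L_*/h$. Apply the Cauchy–Schwarz inequality at that time, and then (7.3) up to $t_0$. $\square$

### 7.2 The weight: choice and properties

Let $\psi=\varphi+\zeta$ satisfy (5.1), and let $t_0<T_*$ be $\delta$-good for $\zeta$.

For $0\le\sigma\le t_0$, let $E_\sigma(t)$ be the evolution of $\Omega$ with stream function $\psi$ on $[0,\sigma]$ and $\varphi$ on $[\sigma,t_0]$. By Lemma 6.1 and (2.1), it exists up to $t_0$ and is smooth in $(\sigma,t)$ on $\{\sigma\le t\le t_0\}$. Note that $E_{t_0}(t_0)=E^\psi(t_0)$.

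Let $L(\sigma,t)$ be the length of $\partial E_\sigma(t)$, and put $m(\sigma)=\|\zeta(\sigma)\|_\infty$.

**Proposition 7.3.** *Let $0<h\le t_0$ and $\sigma=t_0-h$. Then*
$$L(\sigma,t)\le L_*(h):=4e^{2A}L_0\,(t_0/h)^{3\delta}\qquad\text{for }t_0-h/4\le t\le t_0 .$$

*Proof.* *First step: a transport inequality for the length.* We apply Lemma 7.1 with parameter $s=\sigma$ on the interval $[\sigma,t_0]$. There $f=0$ and $B=\|\nabla\varphi\|_\infty$.

Differentiate the identity $E_\sigma(\sigma)=E^\psi(\sigma)$ in $\sigma$. This gives $w+\kappa+\varphi'=\kappa+\psi'$ at $t=\sigma$, that is, $w=\zeta'$. We may therefore take $\Psi_1=\zeta(\sigma,\cdot)$, and (7.1) yields
$$|\Psi|\le m(\sigma)\qquad\text{for }\sigma\le t\le t_0. \tag{7.6}$$

Set $g(t)=\exp\big(-2\int_0^tB(r)^2\,dr\big)\in[e^{-2A},1]$ and $\Lambda(\sigma,t)=g(t)L(\sigma,t)$. By (2.2) and (7.2),
$$\partial_t\Lambda\le-\frac g2\int\kappa^2,\qquad\partial_t\Big(g\int\Psi^2\Big)\le-g\int w^2 .$$
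In particular, $\Lambda$ is nonincreasing in $t$. If $m=m(\sigma)>0$, then
$$\partial_\sigma\Lambda=-g\int\kappa w\le\frac{mg}2\int\kappa^2+\frac g{2m}\int w^2 .$$
With $Q=m\Lambda+\frac g{2m}\int\Psi^2$, and using (7.6), we obtain
$$\partial_\sigma\Lambda+\partial_tQ\le0,\qquad0\le Q\le\tfrac32\,m(\sigma)\,\Lambda. \tag{7.7}$$
If $m(\sigma)=0$, then $w=0$ and (7.7) holds with $Q=0$.

*Second step: the weight.* Our weight is the indicator function of $\{a(\sigma)\le t\le t_0\}$, where
$$a(\sigma)=t_0-\frac{t_0-\sigma}2-\frac32\int_\sigma^{t_0}m(r)\,dr .$$
Its edge moves at speed $\frac{da}{d\sigma}=\frac12+\frac32m(\sigma)$, which exceeds the speed in (7.7). Since $t_0$ is $\delta$-good,
$$\frac{t_0-\sigma}2\le t_0-a(\sigma)\le(1+3\delta)\,\frac{t_0-\sigma}2. \tag{7.8}$$
In particular $a(\sigma)\ge\sigma$, so the weight is supported where (7.7) holds.

*Third step: propagation.* Let
$$N(\sigma)=\int_{a(\sigma)}^{t_0}\Lambda(\sigma,t)\,dt .$$
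By (7.7),
$$\frac{dN}{d\sigma}\le-\Big(\frac12+\frac32m\Big)\Lambda(\sigma,a)+Q(\sigma,a)-Q(\sigma,t_0)\le-\frac12\Lambda(\sigma,a).$$
Because $\Lambda$ is nonincreasing in $t$, we have $\Lambda(\sigma,a)\ge N/(t_0-a)$. With (7.8),
$$\frac{dN}{d\sigma}\le-\frac{N}{(1+3\delta)(t_0-\sigma)}\le-(1-3\delta)\,\frac N{t_0-\sigma}.$$
At $\sigma=0$ we have $\Lambda(0,t)\le L_0$, so $N(0)\le t_0L_0$. Integrating gives
$$N(t_0-h)\le L_0\,h\,(t_0/h)^{3\delta}.$$

If $\sigma=t_0-h$ and $t\ge t_0-h/4$, then $t-a(\sigma)\ge h/4$ by (7.8). Monotonicity in $t$ gives $\Lambda(\sigma,t)\le4N(\sigma)/h$, and the claim follows. $\square$

## 8 Proof of Theorem 5.1

If $t_0\ge T_*$, all the sets are empty. Assume $t_0<T_*$. In this section $C$ depends only on $A$.

### 8.1 Removing the rough part near the final time

We claim that for $0<h\le t_0$,
$$|E^\psi(t_0)\triangle E_{t_0-h}(t_0)|\le CL_0\,t_0^{3\delta}\,h^{1/2-3\delta}. \tag{8.1}$$

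Apply Lemma 7.2 to the family $E_\sigma$, with $t_0-\sigma$ in place of $h$, $M=m(\sigma)$ and $f=0$. Its assumptions hold by (7.6) and Proposition 7.3. At time $t_0$ we get
$$\int|w|\le CL_0\,t_0^{3\delta}\,m(\sigma)\,(t_0-\sigma)^{-\beta},\qquad\beta=\tfrac12+3\delta\le\tfrac34 .$$
An integration by parts and (5.2) give
$$\int_{t_0-h}^{t_0}m(\sigma)(t_0-\sigma)^{-\beta}\,d\sigma\le\frac{\delta}{1-\beta}\,h^{1-\beta}.$$
Together with (6.3), this proves (8.1).

### 8.2 Proof of (5.5)

Take $h=|z|^2>0$. The set $E_{t_0-h}(t_0)$ has perimeter at most $L_*(h)$. It therefore differs from its translate by $z$ on a set of measure at most $|z|L_*(h)$. Adding twice the error (8.1) gives (5.5).

### 8.3 Proof of (5.4)

We may assume $\varepsilon>0$. Let $h=\min(\varepsilon,t_0)$ and $\sigma=t_0-h$. Let $\tilde E_\sigma$ be the analogue of $E_\sigma$ for $\tilde\psi$. By (8.1), applied to $\psi$ and to $\tilde\psi$, it suffices to show that
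$$|E_\sigma(t_0)\triangle\tilde E_\sigma(t_0)|\le CL_*(h)\sqrt h. \tag{8.2}$$

For $s\in[0,1]$, put
$$\varphi^s=(1-s)\varphi+s\tilde\varphi,\qquad\zeta^s=(1-s)\zeta+s\tilde\zeta .$$
Conditions (5.1) and (5.2) are convex, so they hold for $(\varphi^s,\zeta^s)$. Evolve $\Omega$ with $\varphi^s+\zeta^s$ on $[0,\sigma]$ and with $\varphi^s$ on $[\sigma,t_0]$. This family joins $E_\sigma$ to $\tilde E_\sigma$.

Its variation $w$ in $s$ vanishes at $t=0$. Applying Lemma 7.1 on the two time intervals in turn, we find $w=\Psi'$ with $|\Psi|\le\varepsilon$. On $[\sigma,t_0]$ we have $f=\tilde\varphi-\varphi$, and hence
$$\int_\sigma^{t_0}\|f\|_\infty\,dt\le\varepsilon,\qquad\int_\sigma^{t_0}\|\nabla f\|_\infty\,dt\le2\sqrt{Ah}.$$

*Case $h=\varepsilon$.* Proposition 7.3 applies to each member of the family. Lemma 7.2 with $M=\varepsilon$ then gives $\int|w|\le CL_*(h)\sqrt h$ at time $t_0$.

*Case $h=t_0$.* Here $\sigma=0$, and $L\le e^{2A}L_0$ on all of $[0,t_0]$ by (2.2). The same bound on $\int|w|$ follows directly from (7.3).

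Integrating in $s$ and using (6.3) proves (8.2), and with it Theorem 5.1. $\square$

## 9 Proof of Theorems 3.1 and 3.2: approximate sequences

### 9.1 Curves: end of the proof of Theorem 3.1

Let $\psi_n$ be smooth, with $\psi_n\to\psi$ in $\mathcal X$, and write $E_n=E^{\psi_n}$. Given $\eta>0$, choose a smooth $\varphi$ with $\|\psi-\varphi\|_{\mathcal X}<\eta$, and set $\zeta_n=\psi_n-\varphi$. For large $n$ we have $\|\zeta_n\|_{\mathcal X}<\eta$.

Take $\delta=1/12$. By (5.3), the times that fail to be good for $\zeta_n$ or for $\zeta_k$ have measure at most $24\eta$. At those times we use $|E_n\triangle E_k|\le2|\Omega|$, and at the others we use (5.4). This gives
$$\int_0^T|E_n(t)\triangle E_k(t)|\,dt\le C(\varphi,L_0,T)\,\|\psi_n-\psi_k\|_{\mathcal X}^{1/4}+48\,\eta\,|\Omega| .$$

Since $\eta$ is arbitrary, $\mathbf 1_{E_n}$ is a Cauchy sequence in $L^1$, and its limit is an indicator function $\mathbf 1_E$. Interlacing two approximating sequences shows that the limit depends only on $\psi$. A diagonal argument shows that it depends continuously on $\psi\in\mathcal X$.

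*Point i).* The area law and the inclusions hold for smooth flows, and they pass to the limit.

*Point ii).* Pass to a subsequence with $\mathbf 1_{E_n(t)}\to\mathbf 1_{E(t)}$ in $L^1$ for a.e. $t$. Fix $\delta\le1/12$, and take $\eta$ and $\varphi$ as above.

By (5.3) and Fatou's lemma, all times outside a set of measure at most $\eta/\delta$ are $\delta$-good for infinitely many $\zeta_n$. At almost all such times (5.5) passes to the limit. It gives $\mathbf 1_{E(t)}\in W^{s,1}$ for $s<1-6\delta$. Now let $\eta\to0$, and then let $\delta\to0$ along a sequence.

*Point iii).* Extend $\varphi$ and $\zeta$ by zero in time and mollify them in $(t,x)$. The mollified functions converge in $\mathcal X$. They satisfy (5.1) with a fixed $A$, and every time is $1/12$-good for them.

By (5.4), the indicator functions form a Cauchy sequence in $C([0,T];L^1)$. Each of them equals $\mathbf 1_\Omega$ at $t=0$. $\square$

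### 9.2 Level sets: end of the proof of Theorem 3.2

Let $\psi_n\to\psi$ as above, and let $u_0$ be compactly supported in an open disc $D$. Suppose first that $u_0$ is smooth. Then
$$\|u^{\psi_n}-u^{\psi_k}\|_{L^1}=\int_{|\lambda|\le\|u_0\|_\infty}\int_0^T\big|\{u^{\psi_n}(t)>\lambda\}\triangle\{u^{\psi_k}(t)>\lambda\}\big|\,dt\,d\lambda .$$
The inner integral is at most $2T|D|$. It tends to zero for a.e. $\lambda$, by Sard's theorem, (6.4) and Theorem 3.1. Dominated convergence shows that $u^{\psi_n}$ is a Cauchy sequence.

For general $u_0$, choose $v_0\in C_c^\infty(D)$ uniformly close to $u_0$. Both solutions vanish outside the evolution of $D$, so
$$\|u^{\psi_n}-v^{\psi_n}\|_{L^1}\le T\,|D|\,\|u_0-v_0\|_\infty .$$
Hence $u^{\psi_n}$ is again a Cauchy sequence. Uniqueness and continuity of the extension follow as in Section 9.1. Order preservation and nonexpansiveness pass to the limit. $\square$

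### 9.3 Proof of Corollary 3.3

The stream function of a divergence-free $b\in L^{2,1}(\mathbb R^2)$ is the convolution of $b$ with a kernel homogeneous of degree $-1$. That kernel belongs to $L^{2,\infty}$, so
$$\|\psi\|_\infty\le C\|b\|_{L^{2,1}} .$$
By density of $C_c^\infty$ in $L^{2,1}$, the function $\psi$ is continuous and vanishes at infinity.

The stream functions of the $b_n$ are therefore smooth and converge to $\psi$ in $\mathcal X$, and Theorem 3.2 applies. The last assertion needed is the embedding $BV(\mathbb R^2)\subset L^{2,1}(\mathbb R^2)$, which is the Sobolev inequality in Lorentz spaces [Al]. $\square$

## 10 Three dimensions: proof of Theorem 3.4

In space a thin neck pinches off by itself. We use a small drift to cut a ball almost in two, and let the curvature complete the cut.

Take $u_0\in C_c^\infty(B_1)$ with $0\le u_0\le1$ and $u_0=1$ on $B_{0.99}$. When $b=0$, the solution equals $1$ on the ball of radius $\sqrt{0.99^2-4t}$. This proves iii).

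We use cylindrical coordinates $(r,\vartheta,z)$, and set $\Pi=\{z=0,\ r\ge1\}$. Angenent [An2] constructed an embedded torus of revolution, symmetric in $z$, that shrinks homothetically under mean curvature flow. Let $U$ be the closed solid torus it bounds, scaled so as to contain the circle $\{r=1,\ z=0\}$.

### 10.1 The drift

For a smooth cut-off $\chi(r,z)$ compactly supported in $\{r>0\}$, set $S=z\chi$ and
$$W=\operatorname{curl}\Big(\frac Sr\,e_\vartheta\Big)=\frac{-\partial_zS\,e_r+\partial_rS\,e_z}{r}.$$
Let $b(t,x)=R(t)\,W(x/R(t))$, where $\dot R=-R$. In the variable $y=x/R(t)$, the trajectories of $b$ solve $\dot y=y+W(y)$.

Suppose that $\chi=1$ on a rectangle $P$ of the $(r,z)$ half-plane containing $(1,0)$ in its interior. On $P$ the equations are
$$\dot r=r-\frac1r,\qquad\dot z=z .$$
Backward in time, $P$ is thus mapped into itself and contracts to the point $(1,0)$. The plane $\{z=0\}$ is invariant and the circle $\{r=1,z=0\}$ is fixed, so $\Pi$ is invariant as well.

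Fix a small $a>0$. We run two phases.

*First phase.* Take $P_1=\{|r-1|\le a,\ |z|\le a\}$ and a standard cut-off supported in the doubled rectangle. Let $R$ decrease from $R_0=1+4a$ to $a$.

Here $|S|\le Ca$, $|W|\le C$ and $|\nabla W|\le C/a$, and the support of $W$ has volume at most $Ca^2$. Since $\|\nabla b\|_p=R^{3/p}\|\nabla W\|_p$, the norm of $b$ in $L^1_tW^{1,p}_x$ is at most $Ca^{2/p-1}$. Its vector potential has norm at most $Ca$ in $L^1_tL^\infty_x$.

*Second phase.* Take a rectangle $P_2\supset U$ and a cut-off, both independent of $a$. Start from $R=a$, and run long enough for the backward flow in $y$ to map $P_2$ into $P_1$. Call $R_2\le a$ the final value of $R$.

Whatever the duration, the two norms are at most $Ca^{3/p}$ and $Ca^2$ during this phase.

Let $\Phi$ be the resulting diffeomorphism. By construction,
$$\Phi^{-1}\big(R_2(U\cup\Pi)\big)\subset R_0(P_1\cup\Pi),$$
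and the set on the right is disjoint from $\overline B_1$. For small $a$ the field is supported in $B_{1.01}$. Hence $v_0=u_0\circ\Phi^{-1}$ is supported in a compact subset of $B_{1.01}$ that is disjoint from $R_2(U\cup\Pi)$.

### 10.2 The evolution without drift

Let $v$ solve (1.2) with $b=0$ and datum $v_0$. Its support stays in $B_{1.01}$.

The solid torus $R_2U$ evolves as $\rho(t)U$, where $\rho(t)=R_2\sqrt{1-t/t_1}$ and $t_1\le Ca^2$. For $t<t_1$, the support of $v(t)$ stays at distance at least some $d_0>0$ from it.

Choose $0<c<d_0/2$ such that $v_0=0$ on $\{r\ge R_2,\ |z|\le c\}$. The function $v$ vanishes near $\{r=\rho(t),\ |z|\le c\}$. So $v\,\mathbf 1_{\{r>\rho(t)\}}$ is a continuous solution in the slab $\{|z|<c\}$, with zero initial value.

Every continuous function of $z$ alone is a stationary solution. Comparison with $(2|z|/c-1)_+$ shows that $v=0$ on $\{r>\rho(t),\ |z|\le c/2\}$. Letting $t\to t_1$, we find
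$$v(t_1,\cdot)=0\quad\text{on }\{|z|\le c/2\}.$$

Comparison with $\min\big(1,(4|z|/c-1)_+\big)$ now shows that $v$ vanishes on $\{|z|\le c/4\}$ at all later times. Thus $v\mathbf 1_{\{z>0\}}$ and $v\mathbf 1_{\{z<0\}}$ are solutions for $t\ge t_1$. At time $t_1$, each is supported in a half-ball of radius $1.01$.

Such a half-ball has surface area less than $3.1\pi$. It is therefore contained in a smooth, uniformly convex body of surface area less than $3.2\pi$. By [H1], the boundary of that body flows smoothly until it shrinks to a point. Its area decreases at the rate $\int H^2\ge16\pi$, by Willmore's inequality, so it disappears before time $0.2$. By comparison,
$$v\equiv0\qquad\text{for }t\ge t_1+0.2. \tag{10.1}$$

### 10.3 Conclusion

Reparametrize time so that $b$ is smooth and compactly supported in $0<t<1$. This changes neither $\Phi$ nor any $L^1_t$ norm. Put $b^\eta(t,x)=\eta^{-1}b(t/\eta,x)$, which has the same norms, and let $u^\eta$ be the corresponding solution of (1.2).

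The function $u^\eta(\eta t,x)$ solves (1.2) with field $b$ and with the curvature term multiplied by $\eta$. By stability of viscosity solutions, $u^\eta(\eta,\cdot)\to v_0$ uniformly as $\eta\to0$.

Choose $\eta\le a$ with $\|u^\eta(\eta)-v_0\|_\infty\le a$. The drift vanishes after time $\eta$, so nonexpansiveness and (10.1) give
$$\|u^\eta(t)\|_\infty\le a\qquad\text{for }t\ge\eta+t_1+0.2 .$$
For small $a$ this covers all $t\ge0.22$. Letting $a\to0$ along a sequence proves i) and ii). $\square$

## References

[ACM] G. Alberti, G. Crippa, A. Mazzucato. Loss of regularity for the continuity equation with non-Lipschitz velocity field. *Ann. PDE* 5 (2019).

[Al] A. Alvino. Sulla diseguaglianza di Sobolev in spazi di Lorentz. *Boll. Un. Mat. Ital. A* 14 (1977).

[Am] L. Ambrosio. Transport equation and Cauchy problem for BV vector fields. *Invent. Math.* 158 (2004).

[An1] S. Angenent. Parabolic equations for curves on surfaces, I. *Ann. of Math.* 132 (1990).

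[An2] S. Angenent. Shrinking doughnuts. In *Nonlinear Diffusion Equations and Their Equilibrium States 3*, Birkhäuser, 1992.

[BSS] G. Barles, H. M. Soner, P. E. Souganidis. Front propagation and phase field theory. *SIAM J. Control Optim.* 31 (1993).

[BJ] D. Bresch, P.-E. Jabin. Global existence of weak solutions for compressible Navier–Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor. *Ann. of Math.* 188 (2018).

[Ca] L. Caffarelli. Interior a priori estimates for solutions of fully non-linear equations. *Ann. of Math.* 130 (1989).

[CGG] Y.-G. Chen, Y. Giga, S. Goto. Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations. *J. Differential Geom.* 33 (1991).

[CD] G. Crippa, C. De Lellis. Estimates and regularity results for the DiPerna–Lions flow. *J. Reine Angew. Math.* 616 (2008).

[DG] C. De Lellis, V. Giri. Smoothing does not give a selection principle for transport equations with bounded autonomous fields. *Ann. Math. Québec* 46 (2022).

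[DL] R. J. DiPerna, P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. *Invent. Math.* 98 (1989).

[ES] L. C. Evans, J. Spruck. Motion of level sets by mean curvature, I. *J. Differential Geom.* 33 (1991).

[GH] M. Gage, R. Hamilton. The heat equation shrinking convex plane curves. *J. Differential Geom.* 23 (1986).

[Gi] Y. Giga. *Surface Evolution Equations: A Level Set Approach.* Birkhäuser, 2006.

[GGIS] Y. Giga, S. Goto, H. Ishii, M.-H. Sato. Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains. *Indiana Univ. Math. J.* 40 (1991).

[Gr] M. Grayson. The heat equation shrinks embedded plane curves to round points. *J. Differential Geom.* 26 (1987).

[HW] O. Hershkovits, B. White. Avoidance for set-theoretic solutions of mean-curvature-type flows. arXiv:1809.03026.

[Ho] H. Hofer. On the topological properties of symplectic maps. *Proc. Roy. Soc. Edinburgh A* 115 (1990).

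[H1] G. Huisken. Flow by mean curvature of convex surfaces into spheres. *J. Differential Geom.* 20 (1984).

[H2] G. Huisken. Asymptotic behavior for singularities of the mean curvature flow. *J. Differential Geom.* 31 (1990).

[H3] G. Huisken. A distance comparison principle for evolving curves. *Asian J. Math.* 2 (1998).

[KLT] F. Krämer, T. Laux, K. Takasao. Generic mean curvature flow with rough weights. arXiv:2610.21545.

[LST] C. Liu, N. Sato, Y. Tonegawa. On the existence of mean curvature flow with transport term. *Interfaces Free Bound.* 12 (2010).

[LT] Y. Liu, Y. Tonegawa. Existence of curvature flow with forcing in a critical Sobolev space. arXiv:2411.18284.

[OM] Y.-G. Oh, S. Müller. The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology. *J. Symplectic Geom.* 5 (2007).

[ST] A. Sobnack, P. M. Topping. Delayed parabolic regularity for curve shortening flow. Preprint, 2024.

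[TT] K. Takasao, Y. Tonegawa. Existence and regularity of mean curvature flow with transport term in higher dimensions. *Math. Ann.* 364 (2016).

[TY] R. P. Thomas, S.-T. Yau. Special Lagrangians, stable bundles and mean curvature flow. *Comm. Anal. Geom.* 10 (2002).

[Wh] B. White. A local regularity theorem for mean curvature flow. *Ann. of Math.* 161 (2005).
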